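\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Skeletons and stochastic differential equations\\
for superprocesses with irregular interacting drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A superprocess in which the drift of an individual depends on the whole
population is known to be well defined when this dependence is Lipschitz. For
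ordinary diffusions, Girsanov's theorem removes every regularity assumption on
a bounded drift. For superprocesses it is unavailable, because a change of
drift can make the law singular.

We use the skeleton of {\it $t$-prolific individuals} to prove a substitute. In
every dimension, super-Brownian motion with an arbitrary bounded predictable
drift is, at almost every time, absolutely continuous in law with respect to
super-Brownian motion. Its time-integrated relative entropy is bounded by a
multiple of the kinetic energy of the population.

We deduce that the interacting equation has a weak solution for every bounded
measurable drift, and that the solution is unique in law if the drift is merely
continuous, or is measurable with small energy. Smallness cannot be dropped: we
construct a bounded measurable drift for which uniqueness fails from every
non-zero initial state.
\end{abstract}

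\section{Introduction}

This paper concerns the stochastic differential equation (SDE) of a
superprocess whose individuals move with a drift that depends on the current
population. Interaction through the growth rate is well understood, since
Dawson's Girsanov theorem \cite{D78} handles any bounded measurable rate.
Interaction through the motion is harder, because it cannot be removed by a
change of measure. Solutions for continuous coefficients can be obtained by
compactness, as in M\'el\'eard and Roelly \cite{MR93}. Perkins \cite{P92,P95}
developed a stochastic calculus along Brownian trees and used it to solve the
equation under Lipschitz conditions. Under conditions of the same type,
Donnelly and Kurtz \cite{DK99} proved uniqueness for the measure-valued
martingale problem; see also Chapter V of \cite{P02}.

Some special non-Lipschitz interactions have been treated, for example by Adler
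and Tribe \cite{AT98}. There is also recent progress on irregular reaction
terms for one-dimensional equations \cite{MW25,KT26}. However, we know of no
general uniqueness theorem for continuous spatial drifts, and of no existence
theorem for measurable ones. The closest analogue with additive Gaussian noise
is the equation $\dd X=(AX+(-A)^{1/2}F(X))\dd t+\dd W$, for which Priola
\cite{Pr21} proved weak uniqueness when $F$ is locally H\"older continuous.

\medskip

Our tool is the skeleton. Skeletal decompositions of supercritical
superprocesses go back to Evans and O'Connell \cite{EO94}, and were extended in
\cite{EP99,BKM11} among others. Fekete, Fontbona and Kyprianou \cite{FFK20}
recast them as a coupled SDE, in which the skeleton at each time is a Poisson
sample of the superprocess. In the non-spatial setting \cite{FFK19} they also
treat the skeleton of $t$-prolific individuals, meaning those with descendants
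alive at time $t$. It is a spatial version of this finite-horizon skeleton that
we use.

The state at time $t$ depends on the drift only through the motion of the
$t$-prolific individuals. At time $t-h$ there are of order $1/h$ of them.
Removing their drift by Girsanov's theorem therefore costs an entropy of order
$\int_0\dd h/h$, which is infinite, but only logarithmically so. We postpone
the drift along each line of descent in a way that leaves its endpoint
unchanged. The rule for doing this has weights of both signs, and cancels a
constant drift. The cost becomes a Littlewood--Paley square function, which is
integrable in $t$.

Postponing a drift to obtain absolute continuity at a fixed time is the
time-shifted Girsanov method of Mattingly and Suidan \cite{MS05}; see also
\cite{MRS22}. Those works concern equations with additive Gaussian noise. Evans
and Perkins \cite{EP91} proved absolute continuity for superprocesses with the
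same motion and different initial states. Once our entropy estimate is
available, existence follows the pattern of Krylov \cite{K80}, and uniqueness
follows the perturbation and localisation scheme of Stroock and Varadhan
\cite{SV79}. Our counterexample, like that of Nadirashvili \cite{N97} for
measurable diffusion matrices, comes from two approximations of one coefficient
whose solutions have different limits.

We work with quadratic branching and the identity diffusion matrix. In these
two respects our setting is narrower than that of \cite{FFK20}.

\medskip

We finish this section by fixing the model. Section \ref{s2} describes the
particle system that carries the skeleton, and Section \ref{s3} states the main
theorem. Section \ref{s4} links the particle system to an arbitrary solution of
the SDE. The four parts of the theorem are proved in Sections
\ref{s5}--\ref{s8}.

\medskip

\noindent{\bf Superprocess.}
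Fix $d\geq1$ and $\beta>0$. Let $\M$ be the space of finite measures on $\R^d$
with the weak topology, and let $\M_a$ be the set of finite sums of unit point
masses. We write $\la f,\nu\ra=\int f\,\dd\nu$. The space $C_b^k$ consists of
the functions with bounded continuous derivatives up to order $k$.

On a filtered probability space $(\Omega,\F,(\F_t),\PP)$, a {\it drift field}
is a bounded $\R^d$-valued function $b_s(x)$ of $(s,\omega,x)$, measurable for
the product of the predictable and Borel $\sigma$-fields. We consider
continuous adapted $\M$-valued processes $X$ such that, for all $f\in C_b^2$,
\begin{equation}\label{sde}
\la f,X_t\ra=\la f,\mu\ra+\int_0^t\la\tfrac12\Delta f+b_s\cdot\nabla f,X_s\ra
\,\dd s+M_t(f),\qquad t\geq0.
\end{equation}
Here $\mu\in\M$, and $M(f)$ is a continuous local martingale issued from zero
with quadratic variation $2\beta\int_0^t\la f^2,X_s\ra\dd s$. The total mass
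$m_t=\la1,X_t\ra$ is a Feller diffusion whose law does not depend on the drift.
In particular $\sup_{t\leq T}m_t$ has all moments, and each $M(f)$ is a
martingale. By the usual Riemann sum argument, \eqref{sde} extends to smooth
time-dependent test functions.

Suppose that the drift is a fixed vector field $c\in C_b^\infty$, and put
$\mathcal L^c=\frac12\Delta+c\cdot\nabla$. Then $X$ is the superprocess with
motion $\mathcal L^c$ and branching mechanism $\beta z^2$ (see Chapter II of
\cite{P02}). We denote its law at time $t$ by $Q^c_t$, and write $Q_t=Q_t^0$.
For non-negative $f\in C_b^\infty$,
\begin{equation}\label{laplace}
\int\e^{-\la f,\nu\ra}Q_t^c(\dd\nu)=\e^{-\la u_t,\mu\ra},\qquad
\partial_tu_t=\mathcal L^cu_t-\beta u_t^2,\quad u_0=f.
\end{equation}
The function $u$ has bounded derivatives of all orders on bounded time
intervals, and $0\leq u_t\leq\|f\|_\infty$.

Relative entropy is denoted by $H(\,\cdot\,|\,\cdot\,)$. It decreases under
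measurable maps and is jointly lower semicontinuous for weak convergence. The
constant $C$ may change from line to line.

\section{The skeleton}\label{s2}

In this section we fix $T>0$, $\mu\neq0$, $c\in C_b^\infty$ and an integer
$N\geq1$. The material is classical; see for instance \cite{KR11} for Poisson
representations of superprocesses.

\subsection{Embedded particle system}

Under $\mathbf P$, let $Z$ be the following $\M_a$-valued process. Its initial
state is a Poisson random measure with intensity $N\mu$. Particles move
independently with generator $\mathcal L^c$. Each particle dies at rate $\beta
N$ and splits in two at rate $\beta N$. Let $(R_h)$ be the semigroup of $Z$,
and let $\pi_t$ be the law of $Z_t$.

For $f\in C_b^\infty$ with $0\leq f\leq N$, set
\[
G_f(z)=\prod_{x\in z}\big(1-f(x)/N\big),\qquad z\in\M_a,
\]
where atoms are counted with multiplicity. The backward equation for $Z$ gives
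\begin{equation}\label{product}
R_hG_f=G_{u_h},
\end{equation}
with $u$ as in \eqref{laplace}. Hence $\pi_t$ is the law of a Poisson random
measure with random intensity $N\nu$, where $\nu$ has law $Q_t^c$.

\subsection{Prolific individuals}

Let $\mathcal I_s$ be the set of particles alive at time $s$, and let
$(\mathcal H_s)$ be the natural filtration of the labelled system. For $s\leq
t$, let $\mathcal S_s^t$ consist of those $i\in\mathcal I_s$ that have a
descendant, possibly $i$ itself, in $\mathcal I_t$. We call $(\mathcal
S^t_s,s\leq t)$ the {\it $t$-prolific skeleton}. Taking $f=N$ in
\eqref{product}, and using criticality, we have the following.
\begin{itemize}
\item[(S)] Given $\mathcal H_s$, a particle in $\mathcal I_s$ belongs to
$\mathcal S^t_s$ with probability $(1+\beta N(t-s))^{-1}$, and its mean number
of descendants in $\mathcal I_T$ is one.
\end{itemize}
Let $\mathcal G$ be the $\sigma$-field generated by the family trees and
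lifetimes, without the positions. Given $\mathcal G$, the initial positions are
independent with law $\mu/\la1,\mu\ra$, and the particles are driven by
independent Brownian motions $W^i$.

\subsection{Controlled motion}

A {\it control} is a bounded Borel map
$v:[0,T]\times\M_a\times\R^d\to\R^d$. We write
\[
[v_s](z)=\la|v(s,z,\cdot)|^2,z\ra^{1/2}.
\]
Let $\xi^i_s$ be the position at time $s$ of particle $i$ or of its ancestor,
and put $v^i_s=v(s,Z_s,\xi^i_s)$. Define $\mathbf P^v$ by
\[
\frac{\dd\mathbf P^v}{\dd\mathbf P}=\exp\Big\{\int_0^T\sum_{i\in\mathcal I_s}
v^i_s\cdot\dd W^i_s-\frac12\int_0^T[v_s]^2(Z_s)\,\dd s\Big\}.
\]
Given $\mathcal G$ there are finitely many particles, so the density process is
a martingale conditionally on $\mathcal G$. It is also adapted to $(\mathcal
H_s)$. Therefore $\mathbf P^v=\mathbf P$ on $\mathcal G$, and (S) remains true
under $\mathbf P^v$. By Girsanov's theorem, under $\mathbf P^v$ and given
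$\mathcal G$,
\begin{equation}\label{motion}
\dd\xi^i_s=(c(\xi^i_s)+v^i_s)\,\dd s+\dd B^i_s,\qquad i\in\mathcal I_s,
\end{equation}
for independent Brownian motions $B^i$. Let $\pi^v_t$ be the law of $Z_t$ under
$\mathbf P^v$.

\section{SDE with interacting drift}\label{s3}

Let $b:[0,\infty)\times\M\times\R^d\to\R^d$ be bounded and Borel measurable. A
{\it weak solution for $b$} is a process $X$, on some filtered probability
space, that satisfies \eqref{sde} with
\begin{equation}\label{inter}
b_s(x)=b(s,X_s,x).
\end{equation}
We call $\la|b(t,\nu,\cdot)|^2,\nu\ra$ the {\it energy} of $b$ at $(t,\nu)$.
Our condition for uniqueness asks that $b$ be locally close in energy to a
drift without interaction.
\begin{itemize}
\item[(U)] For every point of $[0,\infty)\times\M$ there are an open
neighbourhood $O$, a vector field $c\in C_b^\infty$ and a number
$\kappa<\beta/24$ such that $\la|b(t,\nu,\cdot)-c|^2,\nu\ra\leq\kappa$ for all
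$(t,\nu)\in O$.
\end{itemize}
Every bounded continuous $b$ satisfies (U). Indeed, choose $c$ close to
$b(t_0,\nu_0,\cdot)$ in $L^2(\nu_0)$, and note that
$(t,\nu)\mapsto\la|b(t,\nu,\cdot)-c|^2,\nu\ra$ is continuous. Taking $c=0$, we
see that (U) also holds when the energy is bounded by a constant smaller than
$\beta/24$.

\begin{theorem}\label{thm}
Let $d\geq1$, $\beta>0$ and $\mu\in\M$.
\begin{enumerate}
\item[(i)] If $X$ satisfies \eqref{sde} for an arbitrary drift field, then for
every $T>0$,
\begin{equation}\label{entropy}
\int_0^TH\big(\mathrm{Law}(X_t)\,\big|\,Q_t\big)\,\dd t
\leq\frac{12}{\beta}\,\E\int_0^T\la|b_s|^2,X_s\ra\,\dd s.
\end{equation}
In particular $\mathrm{Law}(X_t)\ll Q_t$ for almost every $t$.
\item[(ii)] A weak solution exists for every bounded Borel $b$.
\item[(iii)] Under {\rm (U)}, and in particular for every bounded continuous
$b$, the weak solution is unique in law.
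\item[(iv)] There is a bounded Borel $b$, independent of $t$, smooth in $x$ and
with energy at most $3\cdot10^5\beta$, that has two weak solutions with
different laws from every $\mu\neq0$. Its supremum norm can be made arbitrarily
small.
\end{enumerate}
\end{theorem}

Thus there is a critical constant $\kappa_d\in[1/24,\,3\cdot10^5]$. For
$\kappa<\kappa_d$, all bounded measurable drifts with energy at most
$\kappa\beta$ give a well-posed equation, and for $\kappa>\kappa_d$ some do
not. We do not determine $\kappa_d$.

\begin{remark}
By (i), at almost every time the interacting process has every almost sure
fixed-time property of super-Brownian motion. For example, for $d\geq2$ the
measure $X_t$ is a constant multiple of the same exact Hausdorff measure on its
support, and for $d\geq4$ this support is totally disconnected (see Chapter III
of \cite{P02}). Remark \ref{exceptional} shows that `almost every' cannot be
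replaced by `every' in (i), even for a deterministic drift.
\end{remark}

\begin{remark}
Existence, and uniqueness for continuous $b$, extend to the branching mechanism
$-\alpha z+\beta(x)z^2$. Here $\beta\in C_b^\infty$ is bounded away from zero,
and $\alpha$ is a bounded Borel function of $(t,X_t,x)$. The measure
$X_t(\dd x)/\beta(x)$ has quadratic coefficient one, drift
$b-\nabla\log\beta$ and a bounded growth rate. Dawson's change of measure
\cite{D78} removes the growth rate.
\end{remark}

The case $\mu=0$ is trivial, and we assume $\mu\neq0$ from now on.

\section{Some integral equations}\label{s4}

A solution of \eqref{sde} does not come with a genealogy. In this section we
show that its Poisson samples nevertheless have the one-dimensional
distributions of a controlled particle system. We keep the notation of Section
\ref{s2}. Constants may depend on $N$, $T$, $\beta$, $c$, $\mu$ and the bound
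on the drift.

A function $F$ on $\M_a$ is, on configurations $z=\sum_{i\leq n}\delta_{x_i}$,
a symmetric function of $(x_1,\dots,x_n)$. For a vector field $v$ we write
$v\cdot\nabla F(z)=\sum_iv(x_i)\cdot\nabla_{x_i}F$. For a control, $v_s\cdot
\nabla F(z)$ is formed with the vector field $v(s,z,\cdot)$.

Let $G$ be bounded and Borel. Conditioning on the first branching event gives,
on configurations of $n$ particles,
\[
R_hG=\e^{-\ell h}P_hG+\int_0^h\ell\e^{-\ell s}P_s[JR_{h-s}G]\,\dd s,\qquad
\ell=2\beta Nn.
\]
Here $J$ is the Markov kernel of a branching event, and $(P_s)$ is the
semigroup of $n$ independent $\mathcal L^c$-diffusions. By the
Bismut--Elworthy--Li formula \cite{EL94}, $P_s$ maps bounded Borel functions to
$C^1$ functions. The derivative in a unit direction of $\R^{nd}$ is given by
integration against a signed kernel of total variation at most
$\e^{T\|\nabla c\|_\infty}s^{-1/2}$. It follows that $G\mapsto v\cdot\nabla
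R_hG(z)$ is integration against a finite signed measure, and that
\begin{equation}\label{gradient}
|v\cdot\nabla R_hG(z)|\leq C\big(h^{-1/2}+\sqrt n\big)\la|v|^2,z\ra^{1/2}
\|G\|_\infty,\qquad 0<h\leq T.
\end{equation}

For the rest of this section, $X$ solves \eqref{sde} with drift $c+b_s$, where
$b$ is a drift field. Given $\F$, let $\widehat Z_s$ be a Poisson random
measure with intensity $NX_s$. Since the law of the total mass does not depend
on the drift, the number of particles has the same law under $\pi_s$, $\pi^v_s$
and $\mathrm{Law}(\widehat Z_s)$. It is a Poisson sum of geometric variables,
and has an exponential tail uniformly in $s\leq T$.

\begin{lemma}\label{mild}
For every control $v$, bounded Borel $G$ and $t\leq T$,
\begin{align}
\pi^v_t(G)&=\pi_t(G)+\int_0^t\pi^v_s\big(v_s\cdot\nabla R_{t-s}G\big)\,\dd s,
\label{mildZ}\\
\E\,G(\widehat Z_t)&=\pi_t(G)+\int_0^t\E\big[b_s\cdot\nabla R_{t-s}G
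(\widehat Z_s)\big]\,\dd s.\label{mildX}
\end{align}
\end{lemma}

\begin{proof}
First take $G=G_f$. Then \eqref{mildZ} follows from \eqref{product} and It\^o's
formula for $G_{u_{t-s}}(Z_s)$. It\^o's formula for $\exp\{-\la
u_{t-s},X_s\ra\}$ gives
\[
\E\,\e^{-\la f,X_t\ra}=\e^{-\la u_t,\mu\ra}-\int_0^t\E\big[\la b_s\cdot\nabla
u_{t-s},X_s\ra\e^{-\la u_{t-s},X_s\ra}\big]\,\dd s.
\]
By Mecke's formula,
\[
\E\big[b_s\cdot\nabla G_{u_{t-s}}(\widehat Z_s)\,\big|\,\F\big]
=-\la b_s\cdot\nabla u_{t-s},X_s\ra\e^{-\la u_{t-s},X_s\ra},
\]
which proves \eqref{mildX} for $G_f$. The functions $G_f$ form a multiplicative
class that contains $1$ and generates the Borel $\sigma$-field of $\M_a$. By
\eqref{gradient}, every term in the two equations is the integral of $G$
against a finite signed measure. The monotone class theorem completes the
proof.
\end{proof}

The next lemma is a Markovian projection in the spirit of Gy\"ongy \cite{G86}.

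\begin{lemma}\label{projection}
There is a control $v$ such that $\widehat Z_t$ has law $\pi_t^v$ for all
$t\leq T$, and, for almost every $s$,
\begin{equation}\label{jensen}
[v_s]^2(\widehat Z_s)\leq\E\big[\la|b_s|^2,\widehat Z_s\ra\,\big|\,
\widehat Z_s\big]\quad\text{almost surely}.
\end{equation}
\end{lemma}

\begin{proof}
For each atom $x$ of $\widehat Z_s$, put $v(s,\widehat
Z_s,x)=\E[b_s(x)\,|\,\widehat Z_s]$. A jointly Borel version, bounded by
$\|b\|_\infty$, is obtained as a Radon--Nikod\'ym derivative with respect to
$\dd s\,\PP(\widehat Z_s\in\dd z)\,z(\dd x)$. Jensen's inequality gives
\eqref{jensen}. By \eqref{mildX}, the laws of the $\widehat Z_t$ solve the same
linear equation \eqref{mildZ} as the $\pi^v_t$.

Let $\delta(t)$ be the total variation norm of the difference of these two
solutions. We use \eqref{gradient} and treat separately the configurations with
more than $k$ particles. For some $\epsilon>0$ and all $k\geq1$, this gives
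\[
\delta(t)\leq C\int_0^t\Big(\sqrt{\frac{k}{t-s}}+k\Big)\delta(s)\,\dd s
+C\e^{-\epsilon k}.
\]
Suppose that $\delta=0$ on $[0,r]$, which is true for $r=0$. Then
$S=\sup_{r\leq t\leq T}\e^{-Ak(t-r)}\delta(t)$ satisfies
\[
S\leq C\big(\sqrt{\pi/A}+1/A\big)S+C\e^{-\epsilon k}.
\]
Fix $A$ so that the coefficient of $S$ on the right is at most $1/2$. Letting
$k\to\infty$ gives $\delta(t)=0$ for $t<r+\epsilon/A$. Finitely many such steps
cover $[0,T]$.
\end{proof}

\section{Proof of Theorem \ref{thm} (i): entropy}\label{s5}

The main step is the following estimate, in which the dependence on $N$ is
explicit. Put
\begin{equation}\label{Lambda}
\Lambda=\big(\sqrt{24}+3T\|\nabla c\|_\infty\big)^2.
\end{equation}

\begin{proposition}\label{key}
For every control $v$,
\[
\int_0^TH(\pi_t^v\,|\,\pi_t)\,\dd t\leq\frac{\Lambda}{2\beta N}\int_0^T
\pi^v_s\big([v_s]^2\big)\,\dd s.
\]
\end{proposition}

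\begin{proof}
Let $\chi(y)=4y^3-3y^2$ on $[0,1]$, so that $\chi(1)=1$ and $|\chi(y)|\leq
3y^2$. Define functions vanishing on $(-\infty,0)$ by
\[
\phi(y)=\frac1{1+y}\,\chi'\Big(\frac1{1+y}\Big)=\frac{12}{(1+y)^3}
-\frac6{(1+y)^2},\qquad\Phi(y)=\frac{6y}{(1+y)^2},\qquad y\geq0.
\]
The cancellation we need is that $\phi=\Phi'$ on the whole line. We have
$\|\phi\|_2^2=24/5$ and $\|\Phi\|_2^2=12$. With $\hat\phi(\zeta)=\int
\e^{-\mathrm i\zeta y}\phi(y)\dd y$, the Cauchy--Schwarz inequality and
Plancherel's theorem give
\[
\int_0^\infty|\hat\phi(\zeta)|^2\frac{\dd\zeta}\zeta
=\int_0^\infty|\hat\phi||\hat\Phi|\,\dd\zeta
\leq\pi\|\phi\|_2\|\Phi\|_2<24.
\]
Set $\phi_h(y)=h^{-1}\phi(y/h)$. By Plancherel's theorem again,
\begin{equation}\label{LP}
\int_0^\infty\|g*\phi_h\|_2^2\,\frac{\dd h}h\leq24\|g\|_2^2,\qquad
g\in L^2(\R;\R^d).
\end{equation}

\smallskip

Now fix $t\leq T$ and work under $\mathbf P^v$. We extend each $v^i$ by zero
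outside its interval of definition. For $s<t$ and $i\in\mathcal I_s$, define
\[
D^i_s=\int_0^sv^i_r\,\chi\Big(\frac{t-s}{t-r}\Big)\dd r,\qquad
\widetilde\xi^i_s=\xi^i_s-D^i_s.
\]
The displacement $D^i_s$ depends only on the ancestral line of $i$ up to time
$s$. Thus the modified paths are continuous and still join at branch points.
Moreover $D^i_0=0$ and $|D^i_s|\leq3(t-s)\|v\|_\infty$. So the modified system
has the same initial positions as the original one, and the same configuration
$Z_t$ at time $t$.

Differentiating in $s$, we get $\dd D^i_s=\big(v^i_s-(v^i*\phi_{t-s})(s)\big)
\dd s$. By \eqref{motion},
\[
\dd\widetilde\xi^i_s=\big(c(\widetilde\xi^i_s)+\gamma^i_{s,t}\big)\dd s
+\dd B^i_s,\qquad
\gamma^i_{s,t}=(v^i*\phi_{t-s})(s)+c(\xi^i_s)-c(\widetilde\xi^i_s).
\]
The drift $\gamma^i_{s,t}$ is bounded and $\mathcal H_s$-measurable.

The skeleton is $\mathcal G$-measurable. Conditionally on $\mathcal G$, apply
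Girsanov's theorem to remove $\gamma$ on the skeleton only, and call the new
measure $\widetilde{\mathbf P}$. Under $\widetilde{\mathbf P}$ the genealogy
and the initial positions have their original law, and the modified skeleton
moves by independent $\mathcal L^c$-diffusions. Hence $Z_t$ has law $\pi_t$
under $\widetilde{\mathbf P}$. Using both statements in (S), we obtain
\begin{align}
H(\pi^v_t\,|\,\pi_t)\leq H(\mathbf P^v\,|\,\widetilde{\mathbf P})
&=\frac12\,\mathbf E^v\int_0^t\sum_{i\in\mathcal S^t_s}|\gamma^i_{s,t}|^2\dd s
\notag\\
&\leq\frac1{2\beta N}\,\mathbf E^v\int_0^t\sum_{i\in\mathcal I_s}
|\gamma^i_{s,t}|^2\frac{\dd s}{t-s}
=\frac1{2\beta N}\,\mathbf E^v\sum_{i\in\mathcal I_T}\int_0^t
|\gamma^i_{s,t}|^2\frac{\dd s}{t-s}.\label{cost}
\end{align}
In the last sum, $\gamma^i_{s,t}$ refers to the ancestor of $i$ at time $s$.

The lines of descent in the last sum do not depend on $t$, so we may integrate
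in $t$ one line at a time. Write $h=t-s$. For fixed $h$, the displacement is
the convolution of $v^i$ with $y\mapsto\chi(h/(h+y))\one_{\{y\geq0\}}$, whose
$L^1$ norm is at most $3h$. Also
$|c(\xi^i_s)-c(\widetilde\xi^i_s)|\leq\|\nabla c\|_\infty|D^i_s|$. By
\eqref{LP}, Young's inequality and the triangle inequality in
$L^2(h^{-1}\dd h\,\dd s)$,
\[
\int_0^T\!\!\int_0^t|\gamma^i_{s,t}|^2\frac{\dd s}{t-s}\,\dd t
\leq\Big(\sqrt{24}+\|\nabla c\|_\infty\Big(\int_0^T9h\,\dd h\Big)^{1/2}\Big)^2
\|v^i\|_2^2\leq\Lambda\int_0^T|v^i_s|^2\dd s.
\]
Finally, (S) gives $\mathbf E^v\sum_{i\in\mathcal I_T}|v^i_s|^2
=\pi^v_s([v_s]^2)$. Integrating \eqref{cost} proves the proposition.
\end{proof}

To prove part (i), take $c=0$, so that $\Lambda=24$, and let $v$ be the control
from Lemma \ref{projection}. By \eqref{jensen},
$\pi^v_s([v_s]^2)\leq N\E\la|b_s|^2,X_s\ra$. Hence
$\int_0^TH(\mathrm{Law}(\widehat Z_t)\,|\,\pi_t)\dd t$ is at most the right-hand
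side of \eqref{entropy}, for every $N$. As $N\to\infty$, the images of
$\mathrm{Law}(\widehat Z_t)$ and $\pi_t$ under $z\mapsto z/N$ converge weakly to
$\mathrm{Law}(X_t)$ and $Q_t$. Lower semicontinuity and Fatou's lemma give
\eqref{entropy}.\hfill$\square$

\section{Proof of Theorem \ref{thm} (ii): existence}\label{s6}

We first note that solutions of \eqref{sde} from $\mu$ with uniformly bounded
drifts have tight laws in $C([0,\infty),\M)$. The moments of the total mass give
$\E|\la f,X_t\ra-\la f,X_s\ra|^4\leq C|t-s|^2$ on bounded time intervals. Next
take $0\leq f_R\leq1$, equal to $0$ for $|x|\leq R$ and to $1$ for $|x|\geq2R$,
with $|\nabla f_R|+|\Delta f_R|\leq C/R$. Equation \eqref{sde} gives first
$\sup_{t\leq T}\E\la f_R,X_t\ra\to0$, and then by Doob's inequality
$\E\sup_{t\leq T}\la f_R,X_t\ra\to0$, uniformly over the family as
$R\to\infty$. Tightness follows from Jakubowski's criterion \cite{J86}.

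Let $\mathsf Q$ be the measure $\dd t\,Q_t(\dd\nu)\,\nu(\dd x)$ on
$[0,\infty)\times\M\times\R^d$.

\begin{proposition}\label{stable}
Let $b^n$ and $b$ be uniformly bounded Borel drifts with $b^n\to b$ almost
everywhere for $\mathsf Q$. If $X^n$ is a weak solution for $b^n$ from $\mu$,
then every limit point of the laws of the $X^n$ is the law of a weak solution
for $b$.
\end{proposition}

\begin{proof}
Suppose that $X^n\to X$ in law, and fix $T$. By part (i) and lower
semicontinuity, the measures $\dd t\,\PP(X^n_t\in\dd\nu)$ and
$\dd t\,\PP(X_t\in\dd\nu)$ on $[0,T]\times\M$ have bounded entropy with respect
to $\dd t\,Q_t(\dd\nu)$. Their densities are therefore uniformly integrable.
The law of the total mass is the same for all of them. Consequently, if
functions $g_k$ are uniformly bounded and tend to zero in $\mathsf Q$-measure
on $\{t\leq T\}$, then
\begin{equation}\label{krylov}
\sup_n\E\int_0^T\la|g_k(t,X^n_t,\cdot)|,X^n_t\ra\,\dd t\longrightarrow0,
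\end{equation}
and the same holds with $X$ in place of $X^n$.

Choose uniformly bounded continuous drifts $\bar b^k$ that converge to $b$ in
this sense. For $f\in C_b^2$, the integral $\int_0^\cdot\la\bar
b^k(s,X_s,\cdot)\cdot\nabla f,X_s\ra\dd s$ is a continuous function of the
path. Apply \eqref{krylov} to $b^k-b$ and to $\bar b^k-b$. It follows that
$(X^n,M^n(f))$ converges in law to $(X,M(f))$, where $M(f)$ is defined by
\eqref{sde} and \eqref{inter}. The moments of the total mass give uniform
integrability. Hence $M(f)$ and $M(f)^2-2\beta\int_0^\cdot\la f^2,X_s\ra\dd s$
are martingales in the filtration of $X$.
\end{proof}

Suppose first that $b(t,\nu,x)=g(t,\la f_1,\nu\ra,\dots,\la f_k,\nu\ra,x)$,
where $g$ and the $f_i$ belong to $C_b^\infty$. On each interval
$(j/n,(j+1)/n]$, run the superprocess with the fixed drift
$b(j/n,X_{j/n},\cdot)$. The resulting processes are tight, and by continuity of
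$b$ each limit point is a weak solution.

By the monotone class theorem, any bounded Borel $b$ is the $\mathsf Q$-almost
everywhere limit of a uniformly bounded sequence of drifts of this form.
Proposition \ref{stable} now proves part (ii).\hfill$\square$

\section{Proof of Theorem \ref{thm} (iii): uniqueness}\label{s7}

We linearise Proposition \ref{key} to obtain an $L^2$ estimate. We then show
that solutions with small energy have square integrable densities, and that the
difference of two such densities vanishes.

For Borel functions $G$ on $[0,T]\times\M_a$ and Borel maps
$w:[0,T]\times\M_a\times\R^d\to\R^d$, not necessarily bounded, write
\[
\|G\|_\pi^2=\int_0^T\pi_t(G_t^2)\,\dd t,\qquad
\|w\|_\pi^2=\int_0^T\pi_s\big([w_s]^2\big)\,\dd s.
\]
The norm of $L^2(\dd t\,Q^c_t(\dd\nu))$ on $[0,T]\times\M$ is denoted by
$\|\cdot\|_Q$.

\begin{lemma}\label{linear}
If $G$ is bounded and $\|w\|_\pi<\infty$, then
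\[
\mathcal B(w,G):=\int_0^T\!\!\int_0^t\pi_s\big(w_s\cdot\nabla R_{t-s}G_t\big)
\,\dd s\,\dd t\leq\Big(\frac{\Lambda}{\beta N}\Big)^{1/2}\|w\|_\pi\|G\|_\pi.
\]
\end{lemma}

\begin{proof}
By \eqref{gradient} and dominated convergence, we may assume that $w$ is
bounded. Equation \eqref{mildZ} shows that $\pi_s^{\epsilon w}\to\pi_s$ in total
variation as $\epsilon\downarrow0$. The law of the number of particles does not
depend on $\epsilon$. Hence \eqref{mildZ} and \eqref{gradient} give
\[
\mathcal B(w,G)=\lim_{\epsilon\downarrow0}\frac1\epsilon\int_0^T
(\pi_t^{\epsilon w}-\pi_t)(G_t)\,\dd t.
\]
For $a>0$, apply the inequality $\pi'(F)\leq H(\pi'|\pi)+\log\pi(\e^F)$ with
$F=a\epsilon(G_t-\pi_t(G_t))$. Uniformly in $t$, it yields
\[
a\epsilon(\pi_t^{\epsilon w}-\pi_t)(G_t)\leq H(\pi_t^{\epsilon w}\,|\,\pi_t)
+\tfrac12a^2\epsilon^2\pi_t(G_t^2)+O(\epsilon^3).
\]
Integrate, use Proposition \ref{key}, divide by $\epsilon^2$ and let
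$\epsilon\downarrow0$. We obtain
\[
a\mathcal B(w,G)\leq\frac\Lambda{2\beta N}\|w\|_\pi^2+\frac{a^2}2\|G\|_\pi^2.
\]
It remains to optimise over $a$.
\end{proof}

\begin{lemma}\label{apriori}
Let $X$ solve \eqref{sde} with drift $c+b_s$, where
$\la|b_s|^2,X_s\ra\leq\kappa$ and $\Lambda\kappa<\beta$. Then
$\dd t\,\PP(X_t\in\dd\nu)$ has a density $\rho$ with respect to
$\dd t\,Q^c_t(\dd\nu)$ on $[0,T]\times\M$, and $\|\rho\|_Q<\infty$.
\end{lemma}

\begin{proof}
Choose $\kappa'>\kappa$ with $q=(\Lambda\kappa'/\beta)^{1/2}<1$. Let $v$ be the
control from Lemma \ref{projection}, and set
$v'=v\one_{\{[v]^2\leq N\kappa'\}}$. The density $\dd\mathbf P^{v'}/\dd\mathbf
P$ has second moment at most $\e^{N\kappa'T}$. Thus
$\rho'_t=\dd\pi^{v'}_t/\dd\pi_t$ satisfies $\|\rho'\|_\pi<\infty$. By
\eqref{mildZ} and Lemma \ref{linear}, for all bounded $G$,
\[
\int_0^T\pi_t\big((\rho'_t-1)G_t\big)\,\dd t=\mathcal B(\rho'v',G)
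\leq q\|\rho'\|_\pi\|G\|_\pi.
\]
It follows that $\|\rho'\|_\pi\leq\sqrt T/(1-q)$, for every $N$.

We next show that the truncation is negligible. In this step $C$ does not
depend on $N$. Given $\F$, the Poisson integral $Y=\la|b_s|^2,\widehat Z_s\ra$
has mean at most $N\kappa$. Its second and fourth cumulants are at most
$N\kappa\|b\|_\infty^2$ and $N\kappa\|b\|_\infty^6$. Hence
$\E(Y-N\kappa)_+^4\leq CN^2$. We also have
\[
y\one_{\{y>N\kappa'\}}\leq CN^{-3}(y-N\kappa)_+^4,
\]
and the right-hand side is convex and increasing in $y$. By \eqref{jensen} and
Jensen's inequality,
\[
H(\mathbf P^v\,|\,\mathbf P^{v'})=\frac12\int_0^T\pi^v_s\big([v_s]^2
\one_{\{[v_s]^2>N\kappa'\}}\big)\dd s\leq\frac CN.
\]
By Pinsker's inequality, $\pi_t^v-\pi_t^{v'}\to0$ in total variation as
$N\to\infty$, uniformly in $t\leq T$. For bounded continuous $F$ on
$[0,T]\times\M$, we conclude that
\[
\int_0^T\E F(t,X_t)\,\dd t=\lim_{N\to\infty}\int_0^T\pi_t\big(\rho'_t\,
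F(t,\cdot/N)\big)\dd t\leq\frac{\sqrt T}{1-q}\|F\|_Q.
\]
The Riesz representation theorem gives the result.
\end{proof}

\begin{proposition}\label{small}
Let $c\in C_b^\infty$, and let $b$ be bounded and Borel with energy everywhere
at most $\kappa<\beta/24$. Then the weak solution for $c+b$ is unique in law,
from every initial time and state.
\end{proposition}

\begin{proof}
By \eqref{Lambda} we may choose $T$, depending only on $c$, $\kappa$ and
$\beta$, so that $q=(\Lambda\kappa/\beta)^{1/2}<1$. Take two solutions from
$\mu$, and let $\rho$ be the difference of their densities in Lemma
\ref{apriori}.

For each $s$, let $\nu$ have law $Q^c_s$ and, given $\nu$, let $z$ be Poisson
with intensity $N\nu$. Write $E_s$ for expectation with respect to this pair.
For atoms $x$ of $z$, define
\[
\rho^N_s(z)=E_s[\rho_s(\nu)\,|\,z],\qquad
w(s,z,x)=E_s[\rho_s(\nu)b(s,\nu,x)\,|\,z].
\]
Jensen's inequality gives
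\[
\|w\|_\pi^2\leq\int_0^TE_s\big[\rho_s(\nu)^2\la|b(s,\nu,\cdot)|^2,z\ra\big]
\dd s\leq N\kappa\|\rho\|_Q^2.
\]
Subtract the equations \eqref{mildX} for the two solutions and integrate in
$t$. This gives $\int_0^T\pi_t(\rho^N_tG_t)\dd t=\mathcal B(w,G)$. By Lemma
\ref{linear},
\[
\int_0^TE_t[\rho_t(\nu)G_t(z)]\,\dd t\leq q\|\rho\|_Q\|G\|_\pi.
\]
Take $G_t(z)=F(t,z/N)$ with $F$ bounded and continuous, and let $N\to\infty$.
Such $F$ are dense in $L^2$, so $\|\rho\|_Q\leq q\|\rho\|_Q$ and $\rho=0$. The
two solutions therefore have the same law at almost every $t\leq T$, and by
continuity at every $t\leq T$.

The same argument applies on $[r,r+T]$ from any initial time $r$ and any
initial state. On path space, the regular conditional distributions of a
solution given the past are almost surely solutions from the current time and
state. As in Section 6.2 of \cite{SV79}, it follows by induction that all
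finite-dimensional distributions are determined.
\end{proof}

We finish with the localisation argument of Section 6.6 of \cite{SV79}. Under
(U), cover $[0,\infty)\times\M$ by countably many of the open sets $O_i$, with
associated vector fields $c_i$. Let $b^i$ equal $b$ on $O_i$ and $c_i$
elsewhere. By part (ii) and Proposition \ref{small}, there is exactly one
solution law for $b^i$ from each starting point. It is a Borel function of the
starting point, since its graph is described by countably many martingale
conditions and is therefore Borel. A solution for $b$, stopped when $(t,X_t)$
leaves $O_i$, can thus be continued as a solution for $b^i$. So its law up to
that exit time is determined.

Fix a metric on $[0,\infty)\times\M$, and put
$\varrho_i(p)=1\wedge\mathrm{dist}(p,O_i^c)$ and $\varrho=\sup_i\varrho_i$. From
the current point $p$, choose the first $i$ with $\varrho_i(p)>\varrho(p)/2$,
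run until the exit from $O_i$, and repeat. By conditioning, the law of a
solution is determined up to each of these successive stopping times. They tend
to infinity, because $\varrho$ is continuous and positive and the paths are
continuous. This proves part (iii).\hfill$\square$

\section{Proof of Theorem \ref{thm} (iv): non-uniqueness}\label{s8}

Dividing $X$ by $\beta$ reduces the problem to $\beta=1$. The scaling
$X_t\mapsto\epsilon^{-2}X_{\epsilon^2t}(\epsilon\,\cdot)$ preserves $\beta$ and
the bound on the energy, and multiplies the supremum norm of the drift by
$\epsilon$. So one example with $\beta=1$ is enough.

The drift will read the sign of a Fourier coefficient of $X_t$ and copy it to a
much lower frequency. A sign can then be handed down from infinite frequency,
and the equation does not say which sign this is. To keep the drift bounded,
only one frequency is forced at a time. The binary digits of the total mass
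decide which one.

\subsection{The drift}

For $j\geq0$, let
\[
\lambda_j=2^{100^j},\qquad\omega_j=\lambda_j^{10},\qquad
\varepsilon_j=\lambda_j^{-1/5},\qquad K=360.
\]
Write $\{y\}$ for the fractional part of $y$, and put
\[
A_j=\big\{m\in[1,2):\{\omega_im\}<\tfrac12\text{ for }1\leq i\leq j\big\}.
\]
The set $A_j$ has Lebesgue measure $2^{-j}$ and at most $2\omega_j+1$ boundary
points. With $\varphi(y)=(-1)\vee(y\wedge1)$, define
\[
U_j(\nu)=\lambda_j\la\cos(\lambda_jx_1),\nu\ra,\qquad
\theta_j(\nu)=\one_{A_j\setminus A_{j+1}}(\la1,\nu\ra)\,
\varphi(U_{j+1}(\nu)),
\]
and
\begin{equation}\label{example}
b(\nu,x)=-K\sum_{j\geq0}\theta_j(\nu)\sin(\lambda_jx_1)\,e_1,
\end{equation}
where $e_1$ is the first coordinate vector. At most one term is non-zero. Thus
$|b|\leq K$, and the energy is at most $2K^2<3\cdot10^5$.

Let $b^{n,\pm}$ be obtained from \eqref{example} by replacing $\theta_n$ with
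$\pm\one_{A_n}(\la1,\nu\ra)$, and $\theta_j$ with $0$ for $j>n$. Then
$b^{n,\pm}=b$ unless $\la1,\nu\ra\in A_n$. The total mass has a density on
$(0,\infty)$, so both sequences converge to $b$ almost everywhere for $\mathsf
Q$.

Fix $\mu\neq0$, and let $X^{n,\pm}$ be weak solutions for $b^{n,\pm}$. By
Section \ref{s6}, along a subsequence they converge in law to weak solutions
$X^\pm$ for $b$. We shall show that for some $j$,
\begin{equation}\label{goal}
\inf_{n>j}\E\,\theta_j(X^{n,+}_2)>0>\sup_{n>j}\E\,\theta_j(X^{n,-}_2).
\end{equation}
The function $\theta_j$ is bounded, and is continuous except where the total
mass lies in a finite subset of $[1,2]$. Hence \eqref{goal} implies that
$X_2^+$ and $X_2^-$ have different laws, which proves part (iv).

\subsection{Preliminary estimates}

Let $X=X^{n,+}$. Write $\theta_j(t)$ for the coefficients of
$b^{n,+}(X_t,\cdot)$, and put $I_j(t)=\one_{A_j}(m_t)$. All times below lie in
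$[1/2,2]$, and $C$ depends only on $\mu$. We say that $Y\geq Y'$ {\it up to}
$\varepsilon$ if $\E(Y'-Y)_+\leq\varepsilon$. This relation is preserved by
conditional expectations and by averaging, and the errors add when such
inequalities are combined.

The variable $m_r$ is a Poisson sum of exponential variables of mean $r$. Its
density on $(0,\infty)$ is therefore positive, continuous and at most $2$. Also
$\E(m_s-m_r)^2=2m_0|s-r|$. If $I_{j-1}(s)\neq I_{j-1}(r)$, then either
$|m_s-m_r|>\lambda_j^{-1/3}$, or $m_r$ is within $\lambda_j^{-1/3}$ of the
boundary of $A_{j-1}$. Since $\omega_{j-1}=\lambda_j^{1/10}$, we obtain for
$j\geq1$,
\begin{equation}\label{slow}
\E|m_s-m_r|+\E|I_{j-1}(s)-I_{j-1}(r)|\leq C\varepsilon_j
\qquad\text{if }|s-r|\leq1/\lambda_j.
\end{equation}

Next, the Laplace transform of the Feller diffusion gives
\[
\big|\E[\e^{\mathrm i\zeta m_{r+h}}\,|\,\F_r]\big|
=\exp\Big\{-\frac{m_r\zeta^2h}{1+\zeta^2h^2}\Big\}.
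\]
Suppose that $m_r\geq1$, $|\zeta|\geq\omega_j$ and $1/\omega_j\leq
h\leq1/\lambda_j$. Then the right-hand side is at most $\e^{-\lambda_j/2}$. By
Weyl's criterion, the conditional law of $\{\omega_jm_{r+h}\}$ tends to the
uniform law as $j\to\infty$, uniformly in these parameters. So there is
$j_0\geq1$ such that, for $j\geq j_0$ and $1/\omega_j\leq h\leq1/\lambda_j$,
\begin{equation}\label{fast}
\tfrac13\leq\PP\big(\{\omega_jm_{r+h}\}<\tfrac12\,\big|\,\F_r\big)\leq\tfrac23
\qquad\text{on }\{m_r\geq1\}.
\end{equation}
Now $I_j(t)=I_{j-1}(t)\one_{\{\{\omega_jt m\}<1/2\}}$ with $\omega_j t m$ read
as $\omega_jm_t$; that is, $I_j(t)$ is $I_{j-1}(t)$ times the indicator of the
event in \eqref{fast}. Use \eqref{slow} to replace $I_{j-1}(t)$ by
$I_{j-1}(t-1/\omega_j)$, apply \eqref{fast}, and replace it back. For $j\geq
j_0$ this gives
\begin{equation}\label{clock}
\E[I_j(t)\,|\,\F_{t-1/\omega_j}]\geq\tfrac13I_{j-1}(t)
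\qquad\text{up to }C\varepsilon_j.
\end{equation}

Finally, let $F_\lambda(t)=\la\cos(\lambda x_1),X_t\ra$. By \eqref{sde},
\begin{equation}\label{mode}
\dd F_\lambda(t)=-\tfrac12\lambda^2F_\lambda(t)\,\dd t
-\lambda\la(b_t\cdot e_1)\sin(\lambda x_1),X_t\ra\,\dd t
+\dd M_t(\cos(\lambda x_1)).
\end{equation}
Solving this linear equation from time $0$ gives, for $\lambda\geq1$,
\begin{equation}\label{fourier}
\E|F_\lambda(t)|\leq m_0\e^{-\lambda^2/4}+\frac{2Km_0+\sqrt{2m_0}}\lambda
\leq\frac C\lambda.
\end{equation}

\subsection{Transmission of the sign}

For $j_0\leq j\leq n$, define
\[
\delta_j=\sup_{1+2^{-j}\leq t\leq2}\E\Big(\tfrac1{18}I_{j-1}(t)
-\E[\theta_j(t)\,|\,\F_{t-1/\omega_j}]\Big)_+.
\]
Since $\theta_n(t)=I_n(t)$, the estimate \eqref{clock} gives $\delta_n\leq
C\varepsilon_n$.

\begin{lemma}\label{recursion}
For $j_0<j\leq n$ we have $\delta_{j-1}\leq2K\delta_j+C\varepsilon_{j-1}$.
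\end{lemma}

\begin{proof}
Fix $t\in[1+2^{-(j-1)},2]$, and put $r=t-1/\lambda_j$, so that $r\geq1+2^{-j}$.
Let
\[
p(s)=\tfrac12\lambda_j^2\e^{-\lambda_j^2(t-s)/2},\qquad
V_j=\lambda_j\int_r^t\e^{-\lambda_j^2(t-s)/2}\,\dd M_s(\cos(\lambda_jx_1)).
\]
Then $\int_r^tp(s)\dd s\in[1/2,1]$ and $\E[V_j^2\,|\,\F_r]\leq2m_r$.

We solve \eqref{mode} from time $r$ with $\lambda=\lambda_j$, and use
\[
2\la\sin(\lambda_ix_1)\sin(\lambda_jx_1),X_s\ra
=F_{|\lambda_i-\lambda_j|}(s)-F_{\lambda_i+\lambda_j}(s).
\]
For $i=j$ the first term is $m_s$. By \eqref{fourier}, the $L^1$ norms of all
the other terms, summed over $i$, are at most $Cj/\lambda_j$. The initial value
contributes $\e^{-\lambda_j/2}U_j(X_r)$, whose $L^1$ norm is at most
$C\e^{-\lambda_j/2}$. Replacing $m_s$ by $m_r$ with the help of \eqref{slow}, we
find
\begin{equation}\label{write}
\E\Big|U_j(X_t)-Km_r\int_r^tp(s)\theta_j(s)\,\dd s-V_j\Big|\leq C\varepsilon_j.
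\end{equation}

The variables $Y_s=\theta_j(s)-\E[\theta_j(s)\,|\,\F_{s-1/\omega_j}]$ are
bounded by $2$. Moreover $Y_s$ and $Y_{s'}$ are orthogonal when
$|s-s'|\geq1/\omega_j$. Thus
\[
\E\Big(\int_r^tp(s)Y_s\,\dd s\Big)^2\leq\frac{4\lambda_j^2}{\omega_j}
\leq4\varepsilon_j^2.
\]
Together with the definition of $\delta_j$ and \eqref{slow}, this shows that
\[
\int_r^tp(s)\theta_j(s)\,\dd s\geq\tfrac1{36}I_{j-1}(r)
\qquad\text{up to }\delta_j+C\varepsilon_j.
\]
On the event $\{I_{j-1}(r)=1\}$ we have $1\leq m_r<2$. Since $K/36=10$,
\eqref{write} gives on this event
\[
U_j(X_t)\geq10+V_j-\mathcal E,\qquad\text{where }\mathcal E\geq0\text{ and }
\E\,\mathcal E\leq2K\delta_j+C\varepsilon_j.
\]
On the same event it follows that
\[
1-\varphi(U_j(X_t))\leq2\cdot\one_{\{V_j<-9\}}+\mathcal E,\qquad
2\,\PP(V_j<-9\,|\,\F_r)\leq\tfrac8{81}<\tfrac16.
\]

Let $\Gamma$ be the event that $\{\omega_jm_t\}\geq1/2$. By definition,
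\[
\theta_{j-1}(t)=I_{j-1}(t)\one_\Gamma\,\varphi(U_j(X_t))
\geq I_{j-1}(t)\big(\one_\Gamma-(1-\varphi(U_j(X_t)))\big).
\]
Replace $I_{j-1}(t)$ by $I_{j-1}(r)$, condition on $\F_r$ using \eqref{fast},
and replace it back. We obtain
\[
\E[\theta_{j-1}(t)\,|\,\F_r]\geq\big(\tfrac13-\tfrac16\big)I_{j-1}(t)
\qquad\text{up to }2K\delta_j+C\varepsilon_j.
\]
Now condition on $\F_{t-1/\omega_{j-1}}\subset\F_r$, and apply \eqref{clock}
with $j-1$ in place of $j$. This proves the lemma.
\end{proof}

Iterating Lemma \ref{recursion} gives, uniformly in $n\geq j\geq j_0$,
\[
\delta_j\leq C\sum_{i\geq j}(2K)^{i-j}\varepsilon_i\leq C\varepsilon_j.
\]
Let $a_\mu>0$ be the minimum of the density of $m_2$ on $[1,2]$. For $n>j\geq
j_0$,
\[
\E\,\theta_j(X^{n,+}_2)\geq\tfrac1{18}\PP(m_2\in A_{j-1})-\delta_j
\geq\tfrac19a_\mu2^{-j}-C\varepsilon_j.
\]
The right-hand side is positive for large $j$, and does not depend on $n$.
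Since $\varphi$ is odd, the same proof applies to $X^{n,-}$ with $\theta_j$,
$U_j$ and $V_j$ replaced by their negatives. This establishes \eqref{goal} and
completes the proof of Theorem \ref{thm}.\hfill$\square$

\begin{remark}\label{exceptional}
Exceptional times do occur in part (i). Take $\beta=1$ and the deterministic
drift $b_s(x)=-\sin(\lambda_jx_1)e_1$ when
$\lambda_j^{-2}<2-s\leq2\lambda_j^{-2}$ for some $j$, with $b_s=0$ otherwise.
The proof of \eqref{write} gives
\[
U_j(X_2)-(\e^{-1/2}-\e^{-1})m_2-V_j\longrightarrow0\quad\text{in }L^1.
\]
Moreover $|\E V_iV_j|\leq C\lambda_i/\lambda_j$ for $i\leq j$. Hence
$n^{-1}\sum_{j\leq n}U_j(X_2)$ converges in probability to
$(\e^{-1/2}-\e^{-1})m_2$. Without drift, the same averages converge to zero.
The law of $X_2$ and $Q_2$ are therefore mutually singular on
$\M\setminus\{0\}$. In particular, part (i) has no counterpart for the laws of
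the paths.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AT98} Adler, R. J. and Tribe, R. (1998). Uniqueness for a historical
SDE with a singular interaction. {\it J. Theoret. Probab.} {\bf 11}, 515--533.

\bibitem{BKM11} Berestycki, J., Kyprianou, A. E. and Murillo-Salas, A. (2011).
The prolific backbone for supercritical superprocesses. {\it Stoch. Process.
Appl.} {\bf 121}, 1315--1331.

\bibitem{D78} Dawson, D. A. (1978). Geostochastic calculus. {\it Canad. J.
Statist.} {\bf 6}, 143--168.

\bibitem{DK99} Donnelly, P. and Kurtz, T. G. (1999). Particle representations
for measure-valued population models. {\it Ann. Probab.} {\bf 27}, 166--205.

\bibitem{EL94} Elworthy, K. D. and Li, X.-M. (1994). Formulae for the
derivatives of heat semigroups. {\it J. Funct. Anal.} {\bf 125}, 252--286.

\bibitem{EP99} Engl\"ander, J. and Pinsky, R. G. (1999). On the construction
and support properties of measure-valued diffusions on $D\subseteq\R^d$ with
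spatially dependent branching. {\it Ann. Probab.} {\bf 27}, 684--730.

\bibitem{EO94} Evans, S. N. and O'Connell, N. (1994). Weighted occupation time
for branching particle systems and a representation for the supercritical
superprocess. {\it Canad. Math. Bull.} {\bf 37}, 187--196.

\bibitem{EP91} Evans, S. N. and Perkins, E. (1991). Absolute continuity results
for superprocesses with some applications. {\it Trans. Amer. Math. Soc.} {\bf
325}, 661--681.

\bibitem{FFK19} Fekete, D., Fontbona, J. and Kyprianou, A. E. (2019). Skeletal
stochastic differential equations for continuous-state branching processes.
{\it J. Appl. Probab.} {\bf 56}, 1122--1150.

\bibitem{FFK20} Fekete, D., Fontbona, J. and Kyprianou, A. E. (2020). Skeletal
stochastic differential equations for superprocesses. {\it J. Appl. Probab.}
{\bf 57}, 1111--1134.

\bibitem{G86} Gy\"ongy, I. (1986). Mimicking the one-dimensional marginal
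distributions of processes having an It\^o differential. {\it Probab. Theory
Relat. Fields} {\bf 71}, 501--516.

\bibitem{J86} Jakubowski, A. (1986). On the Skorokhod topology. {\it Ann. Inst.
H. Poincar\'e Probab. Statist.} {\bf 22}, 263--285.

\bibitem{KT26} Koskela, J. and Tough, O. (2026). Well-posedness for
Wright--Fisher SPDEs with measurable drift. arXiv:2609.23518.

\bibitem{K80} Krylov, N. V. (1980). {\it Controlled Diffusion Processes}.
Springer.

\bibitem{KR11} Kurtz, T. G. and Rodrigues, E. R. (2011). Poisson
representations of branching Markov and measure-valued branching processes.
{\it Ann. Probab.} {\bf 39}, 939--984.

\bibitem{MRS22} Mattingly, J. C., Romito, M. and Su, L. (2021). The Gaussian
structure of the singular stochastic Burgers equation. arXiv:2104.07492.

\bibitem{MS05} Mattingly, J. C. and Suidan, T. M. (2005). The small scales of
the stochastic Navier--Stokes equations under rough forcing. {\it J. Stat.
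Phys.} {\bf 118}, 343--364.

\bibitem{MR93} M\'el\'eard, S. and Roelly, S. (1993). Interacting measure
branching processes. Some bounds for the support. {\it Stochastics Stochastics
Rep.} {\bf 44}, 103--121.

\bibitem{MW25} Mytnik, L. and Weinberger, J. (2025). Weak existence and
uniqueness for super-Brownian motion with irregular drift. arXiv:2509.10984.

\bibitem{N97} Nadirashvili, N. (1997). Nonuniqueness in the martingale problem
and the Dirichlet problem for uniformly elliptic operators. {\it Ann. Scuola
Norm. Sup. Pisa Cl. Sci.} {\bf 24}, 537--549.

\bibitem{P92} Perkins, E. (1992). Measure-valued branching diffusions with
spatial interactions. {\it Probab. Theory Relat. Fields} {\bf 94}, 189--245.

\bibitem{P95} Perkins, E. (1995). On the martingale problem for interactive
measure-valued branching diffusions. {\it Mem. Amer. Math. Soc.} {\bf 115},
no.~549.

\bibitem{P02} Perkins, E. (2002). Dawson--Watanabe superprocesses and
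measure-valued diffusions. In {\it Lectures on Probability Theory and
Statistics (Saint-Flour, 1999)}, Lecture Notes in Math. {\bf 1781}. Springer.

\bibitem{Pr21} Priola, E. (2021). An optimal regularity result for Kolmogorov
equations and weak uniqueness for some critical SPDEs. {\it Ann. Probab.} {\bf
49}, 1310--1346. Correction: arXiv:2210.07096.

\bibitem{SV79} Stroock, D. W. and Varadhan, S. R. S. (1979). {\it
Multidimensional Diffusion Processes}. Springer.

\end{thebibliography}

\end{document}
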